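# Bergman kernels and the pseudoeffectivity of canonical bundles of foliations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Berndtsson and Păun proved that the fibrewise Bergman kernel of a projective fibration is a semipositive metric on the twisted relative canonical bundle. We prove the corresponding theorem for every singular holomorphic foliation, of any rank, on any complete Kähler manifold. The main tool is an Ohsawa–Takegoshi theorem with singular weights and sharp constant that needs no pseudoconvexity. This tool also answers Ohsawa's question on $L^2$ extension in complete Kähler domains.

## 1. Introduction

Manifolds are Hausdorff and second countable, and $\Delta$ is the unit disc. A manifold is *complete Kähler* if it admits a complete Kähler metric. Examples are compact Kähler manifolds, Stein manifolds, weakly pseudoconvex Kähler manifolds, and their coverings.

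A line bundle $L$ with singular metric $e^{-\varphi}$ is *semipositive* if the local weights $\varphi$ are plurisubharmonic (psh). We allow psh functions to be identically $-\infty$.

Suppose $L$ is given on, or pulled back to, a complex manifold $Z$. Write an $L$-valued form of top degree locally as $f=f'\,dz\otimes e$. Let $A(Z)$ be the Hilbert space of holomorphic such forms with
$$\|f\|^2=\int_Z|f'|^2e^{-\varphi}\,d\lambda(z)<\infty .$$
Here $d\lambda$ is Lebesgue measure and $0\cdot\infty=0$. The Bergman kernel is $B_Z(x)=\sup_{\|f\|\le1}|f'(x)|^2$. Its logarithm is a weight on $K_Z+L$.

### 1.1 Known results

Let $p:X\to Y$ be a surjective projective map of manifolds and let $L$ be semipositive. Theorem 0.1 of [BP], which builds on [MY, Be2], says the following. If $A(X_y)\ne0$ for one regular value $y$, then the kernels $B_{X_y}$ extend to a nontrivial semipositive metric on $K_{X/Y}+L$. The same paper treats Stein submersions. The best later results that I know are these.

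* **Fibrations.** Guan and Zhou [GZ] derived psh variation from sharp $L^2$ extension. Cao [C] and Zhou–Zhu [ZZ1, ZZ2] extended the theorem to proper Kähler fibrations, using sharp extension theorems that in [ZZ1] cover weakly pseudoconvex Kähler manifolds. For proper fibrations there are also versions for pluricanonical forms and direct images [C, PT, ZZ2], higher direct images [QZZ], and twisted Kähler–Einstein currents [LPWZ].
* **Foliations.** Brunella [Br] proved that the leafwise Poincaré metric of a foliation by curves on a compact Kähler manifold has psh variation. Cao and Păun [CP, §1] point out that this result applies only to rank one. In higher rank, [CaP, Ou, CP] obtain pseudoeffectivity results for the canonical bundle of a foliation from algebraicity criteria, without constructing a leafwise metric.
* **Extension.** Ohsawa asked whether the theorem of [OT] holds on bounded complete Kähler domains; see [W]. Chen, Wu and Wang [CWW] proved this for extension from a single point. Xieping Wang [W] generalized their result to twisted canonical bundles on complete Kähler domains in Stein manifolds.

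### 1.2 New results

A *foliation* on $X$ is a saturated involutive coherent subsheaf $\mathcal F\subset T_X$. It is a subbundle on an open set $X^\circ$ whose complement is analytic of codimension at least two. Leaves are taken in $X^\circ$. We put $K_{\mathcal F}=(\det\mathcal F)^*$.

For $x\in X^\circ$, let $\widehat\Lambda_x$ be the holonomy covering of the leaf through $x$, and put
$$d(x)=\dim A(\widehat\Lambda_x)\in\{0,1,\dots,\infty\}.$$
The Bergman kernel of $\widehat\Lambda_x$ is invariant under deck transformations, so it descends to the leaf. Together these kernels define a weight $\log B_{\mathcal F}$ on $(K_{\mathcal F}+L)|_{X^\circ}$.

**Theorem A.** *Let $\mathcal F$ be a foliation of any rank on a connected complete Kähler manifold $X$, and let $(L,\varphi)$ be semipositive.*

1. *The weight $\log B_{\mathcal F}$ is psh on $X^\circ$. No regularization is needed and no leaf is excluded.*
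2. *If $d(x)\neq0$ for one $x\in X^\circ$, then $\log B_{\mathcal F}\not\equiv-\infty$, and it extends to a psh weight on $K_{\mathcal F}+L$ over $X$. In particular $K_{\mathcal F}+L$ is pseudoeffective.*
3. *The function $d$ equals $\sup d$ outside a locally pluripolar set.*

The case $\mathcal F=\ker dp$ gives [BP, Theorem 0.1] with neither projectivity nor properness.

**Corollary B.** *Let $X$ and $L$ be as above. Let $p:X\to Y$ be a holomorphic map to a manifold, and assume that the set $X'$ where $p$ is a submersion is nonempty. Suppose $A(X'_y)\ne0$ for one $y$. Then the kernels $B_{X'_y}$ extend to a nontrivial semipositive metric on $K_{X/Y}+L$ over $X$. Its curvature current dominates the zero divisor $R$ of the natural map $K_{\mathcal F}\to K_{X/Y}$.*

Other coverings of the leaves are also allowed. A *family of leaf coverings* consists of a holomorphic submersion $s:G\to S$ and a holomorphic map $\rho:G\to X^\circ$ which restricts, on each component of each fibre $G_y$, to an unramified covering of a leaf.

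**Theorem C.** *Let $\mathcal F$ be a foliation on a complete Kähler manifold, $G\to S$ a family of leaf coverings, and $(L,\varphi)$ a semipositive line bundle on $G$. Then $g\mapsto\log B_{G_{s(g)}}(g)$ is a psh weight on $K_{G/S}+L$.*

The analytic input is a slightly more general form of the following statement.

**Theorem D.** *Let $M$ be complete Kähler and let $(L,\varphi)$ be semipositive. Let $t:M\to\Delta$ be holomorphic, with $dt\neq0$ along $Z=t^{-1}(0)$. For every $f\in A(Z)$ there is $F\in A(M)$ with*
$$F=f\wedge dt\ \text{ on }Z,\qquad \|F\|^2\le\pi\|f\|^2 .$$

The constant is attained on $Z\times\Delta$. Taking $t$ affine answers Ohsawa's question for hyperplanes. Iteration answers it for all affine subspaces, since a closed submanifold of a complete Kähler manifold is complete Kähler.

To my knowledge Theorems A, C and D are new. I claim no improvement of the pluricanonical results cited above. In fact §8 shows that the pluricanonical analogue of Theorem A is false.

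### 1.3 Method

Several ideas are borrowed. Twisted estimates come from [OT], and the formulation of extension as a $\bar\partial$-equation for a current comes from [Be1]. Choosing weights by differential equations follows [Bł, GZ], and the passage from sharp extension to plurisubharmonicity is that of [GZ]. Lemma 5.2 plays the role of the Siu-type lemma in [ZZ2]. Tubes formed by coverings of leaves go back to Il'yashenko and Suzuki; see [Br].

There are two main new points.

* Cutting off along a noncompact fibre destroys $\bar\partial$-closedness. Proposition 4.1 controls the resulting error uniformly, by using the twisted estimate a second time, in degree two.
* Over a disc, a family of leaf coverings is Stein above every flow box. Its natural metric need not be complete, but the Bochner inequality still holds (§3).

## 2. Quoted results

**(Q1)** [Bł, Theorem 1]. Let $P$ be a polydisc and $\varphi$ a psh function on $U=P\times\{|t|<\epsilon\}$. Every holomorphic function $f$ on $P\times\{0\}$ has a holomorphic extension $F$ to $U$ with $\int_U|F|^2e^{-\varphi}\le\pi\epsilon^2\int_P|f|^2e^{-\varphi}$.

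**(Q2)** The Morrey–Kohn–Hörmander inequality [Hö; MM, §§1.4, 3.5]. Let $\Omega$ be a relatively compact, smoothly bounded, pseudoconvex open set in a Kähler $N$-fold. Let $\varphi$ be smooth near $\overline\Omega$. For $(N,q)$-forms $\alpha$ in the domain of the maximal $\bar\partial$ on $\Omega$ and of its Hilbert adjoint,
$$\|\bar\partial\alpha\|^2+\|\bar\partial^*\alpha\|^2\ge\|\nabla''\alpha\|^2+\big([i\partial\bar\partial\varphi,\Lambda_\omega]\alpha,\alpha\big).$$
Here $\nabla''$ is the $(0,1)$-part of the covariant derivative. It does not depend on $\varphi$.

**(Q3)** [BL]. For a complex of closed, densely defined operators $d$ between Hilbert spaces, $d+d^*$ and $dd^*+d^*d$ are self-adjoint on their natural domains.

We also use these classical facts.

* A psh function on a Stein manifold is a decreasing limit of smooth psh functions (Fornæss–Narasimhan).
* If $\varphi$ is psh, then $e^{-\varphi}$ is integrable near every point where $\varphi>-\infty$.
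* Psh functions extend across analytic sets of codimension at least two (Grauert–Remmert).
* Open Riemann surfaces are Stein (Behnke–Stein).

## 3. The Bochner inequality on tame manifolds

**Definition 3.1.** A Kähler manifold $(M,\omega)$ is *tame* if there is a smooth map $\rho$ from $M$ to a complete Riemannian manifold $X$ such that:

* $|d\rho|\le1$;
* each point of $X$ has an open neighbourhood $W$ for which $\rho^{-1}(W)$ is Stein and $H^2(\rho^{-1}(W),\mathbb Z)=0$.

The sets $\rho^{-1}(W)$ may be empty or disconnected. Every line bundle on them is trivial. A complete Kähler metric is tame, with $\rho$ the identity.

In §§3–5, $(M,\omega)$ is tame of dimension $N$, the map $t:M\to\Delta$ is holomorphic, and $(L,\varphi)$ is semipositive. We discard the components of $M$ on which $\varphi\equiv-\infty$, since there is nothing to extend there. After adding $i\,dt\wedge d\bar t$ to $\omega$, we may assume that $|dt|$ is bounded. Let $\iota$ be the pointwise adjoint of $d\bar t\wedge\cdot$.

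We regard $L$-valued $(N,q)$-forms as $(0,q)$-forms with values in $K_M+L$. In §§3–5, **the symbols $|\alpha|^2$ and $\langle\alpha,\beta\rangle$ for such forms include the factor $e^{-\varphi}d\lambda$.** Let $H^q$ be the corresponding $L^2$ space.

The maximal operator $\bar\partial$ is closed, because $H^q$ embeds continuously in $L^2_{\rm loc}$. It is densely defined, because $e^{-\varphi}$ is locally integrable off a closed null set. Let $\vartheta$ be its Hilbert adjoint, and put $\mathcal D=\operatorname{Dom}\bar\partial\cap\operatorname{Dom}\vartheta$.

If $\chi$ is smooth and real, with $\chi$ and $|d\chi|$ bounded, then multiplication by $\chi$ preserves both domains, and
$$\bar\partial(\chi\alpha)=\chi\bar\partial\alpha+\bar\partial\chi\wedge\alpha,\qquad
\vartheta(\chi\alpha)=\chi\vartheta\alpha-(\bar\partial\chi\wedge\cdot)^*\alpha. \tag{1}$$

**Lemma 3.2.** *Let $\psi$ be smooth and subharmonic near $\overline\Delta$, and suppose that $\varphi-\psi(t)$ is psh. Then, for all $\alpha\in\mathcal D$,*
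$$Q(\alpha):=\int\psi_{t\bar t}|\iota\alpha|^2\le\|\bar\partial\alpha\|^2+\|\vartheta\alpha\|^2 .$$

*Proof.* In the first two steps we prove the stronger inequality
$$\|\nabla''\alpha\|^2+Q(\alpha)\le\|\bar\partial\alpha\|^2+\|\vartheta\alpha\|^2. \tag{2}$$

*Step 1: $M$ is Stein and $L$ is trivial.* Exhaust $M$ by smoothly bounded strictly pseudoconvex sets $\Omega_\nu\Subset M$. Choose smooth $\varphi_\nu\downarrow\varphi$ with $\varphi_\nu-\psi(t)$ psh. A subscript $\nu$ on a norm or operator refers to $(\Omega_\nu,\varphi_\nu)$.

We need a compactness remark. If $\|b_\nu\|_\nu$ is bounded, then a subsequence converges weakly in $L^2_{\rm loc}$ to some $b$, and
$$\|b\|\le\liminf\|b_\nu\|_\nu,\qquad (b_\nu,h)_\nu\to(b,h)\quad\text{whenever }\|h\|<\infty. \tag{3}$$
To see this, take a weak limit of $1_{\Omega_\nu}e^{-\varphi_\nu/2}b_\nu$ in unweighted $L^2$. Then use that $e^{\varphi_\nu/2}\to e^{\varphi/2}$ locally boundedly and that $1_{\Omega_\nu}e^{-\varphi_\nu/2}h\to e^{-\varphi/2}h$ strongly.

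We work with forms of all degrees $q$ at once. Put $D=\bar\partial+\vartheta$ and $h=(D+i)\alpha$. By (Q3) we can solve $(D_\nu+i)\alpha_\nu=h|_{\Omega_\nu}$, and
$$\|\alpha_\nu\|_\nu^2+\|\bar\partial\alpha_\nu\|_\nu^2+\|\vartheta_\nu\alpha_\nu\|_\nu^2=\|h\|_\nu^2\le\|h\|^2 .$$
By (Q2),
$$\|\alpha_\nu\|_\nu^2+\|\nabla''\alpha_\nu\|_\nu^2+Q_\nu(\alpha_\nu)\le\|h\|^2. \tag{4}$$

Pass to a subsequence along which $\alpha_\nu$, $\bar\partial\alpha_\nu$ and $\vartheta_\nu\alpha_\nu$ converge as in (3), with limits $\alpha_\infty$, $\bar\partial\alpha_\infty$ and $\gamma$. For $b\in\operatorname{Dom}\bar\partial$ on $M$,
$$(\alpha_\infty,\bar\partial b)=\lim(\alpha_\nu,\bar\partial b)_\nu=\lim(\vartheta_\nu\alpha_\nu,b)_\nu=(\gamma,b).$$
Thus $\alpha_\infty\in\mathcal D$ and $(D+i)\alpha_\infty=h$. Since $D+i$ is injective, $\alpha_\infty=\alpha$.

Now apply (3) to the three terms of (4). Since $\|h\|^2=\|\alpha\|^2+\|\bar\partial\alpha\|^2+\|\vartheta\alpha\|^2$, we obtain (2).

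*Step 2: $M$ is tame and $\alpha$ vanishes outside $\rho^{-1}(K)$, with $K$ compact.* Choose finitely many sets $W_j$ as in Definition 3.1 and real functions $\chi_j\in C_c^\infty(W_j)$ with $\sum\chi_j^2=1$ near $K$. Pull the $\chi_j$ back to $M$, where they have bounded gradients.

If $b\in\operatorname{Dom}\bar\partial$ on $\rho^{-1}(W_j)$, then $\chi_jb$, extended by zero, lies in $\operatorname{Dom}\bar\partial$ on $M$. Hence $\chi_j\alpha$ belongs to the space $\mathcal D$ of the manifold $\rho^{-1}(W_j)$, with adjoint given by (1). So Step 1 applies to each $\chi_j\alpha$. In particular $\|\nabla''\alpha\|<\infty$.

Put $E=\int\sum_j|\bar\partial\chi_j|^2|\alpha|^2$. We have $\sum\chi_jd\chi_j=0$ on the support of $\alpha$. Also $|\sigma\wedge\alpha|^2+|(\sigma\wedge\cdot)^*\alpha|^2=|\sigma|^2|\alpha|^2$ for every $(0,1)$-form $\sigma$. These give the usual localization identities
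$$\sum_j\big(\|\bar\partial(\chi_j\alpha)\|^2+\|\vartheta(\chi_j\alpha)\|^2\big)=\|\bar\partial\alpha\|^2+\|\vartheta\alpha\|^2+E,$$
$$\sum_j\big(\|\nabla''(\chi_j\alpha)\|^2+Q(\chi_j\alpha)\big)=\|\nabla''\alpha\|^2+Q(\alpha)+E.$$
The term $E$ cancels, and (2) follows.

*Step 3: the general case.* Since $X$ is complete, there are $\chi_j\in C_c^\infty(X,[0,1])$ with $\chi_j\to1$ and $\sup|d\chi_j|\to0$. By (1), $(\chi_j\circ\rho)\alpha\to\alpha$ in the graph norm. Apply Step 2 and let $j\to\infty$. ∎

## 4. The $\bar\partial$-equation with data that are not closed

Fix $\kappa,\epsilon\in(0,1)$. Choose a smooth function $m=m_\epsilon$ on $[0,\infty)$ with
$$m=0\text{ near }0,\qquad m=1\text{ near }[\epsilon^2,\infty),\qquad 0\le m'\le\kappa^{-1}\epsilon^{-2}.$$
Put $M_\epsilon=\{|t|<\epsilon\}$. Functions of a variable $r$ are regarded as functions on $M$ through $r=|t|^2$.

**Proposition 4.1.** *Let $h$ be an $L$-valued $(N,0)$-form on $M_\epsilon$ such that $h$ and $\bar\partial h$ are square integrable. Then there are $u\in H^0$ and $v\in H^1$ with*
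$$\bar\partial u+v=m'\,d\bar t\wedge h,$$
$$\int|t|^{2\kappa}|u|^2\le\frac1{\kappa^3\epsilon^2}\int_{M_\epsilon}|h|^2,\qquad
\int|t|^{2\kappa}|v|^2\le\frac1{\kappa^3\epsilon^2}\int_{M_\epsilon}|\bar\partial h|^2 .$$

*Proof. Step 1: three weights.* Choose a smooth, positive, nonincreasing function $c$ on $[0,\infty)$ with $c(r)\le r^{-\kappa}$, and with equality on the support of $m$. Define
$$a(r)=\int_r^{1/\kappa}\frac{m(x)}{x\,c(x)}\,dx,\qquad w(r)=\int_r^{1/\kappa}\frac{a(x)m(x)}x\,dx .$$
The functions $a,c,w$ are smooth and positive on $[0,1]$, and $a\le\int_0^{1/\kappa}x^{\kappa-1}dx\le\kappa^{-2}$.

We have $w'=caa'$. Since $c$ is nonincreasing, integration gives $w\le ca^2/2$. Also $(rw')'=-(am)'=cr(a')^2-am'$. In terms of $t$, these relations give
$$w\le ca^2,\qquad w_t=ca\,a_t,\qquad w_{t\bar t}=c|a_t|^2-am'. \tag{5}$$
In particular $\psi=-\log w$ is subharmonic, because
$$w\psi_{t\bar t}=|w_t|^2/w-w_{t\bar t}=am'+c\,(ca^2/w-1)|a_t|^2\ge0 .$$

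*Step 2: an inequality in every degree.* Apply Lemma 3.2 with the weight $\varphi+\psi$. The spaces and domains are unchanged, and the adjoint becomes $w^{-1}\vartheta(w\,\cdot)$. Written with the weight $\varphi$, the lemma says that for $\alpha\in\mathcal D$,
$$\int\big(|w_t|^2/w-w_{t\bar t}\big)|\iota\alpha|^2\le\int w|\bar\partial\alpha|^2+\int w\,|\vartheta\alpha-w^{-1}w_t\,\iota\alpha|^2 .$$
Put
$$\xi=\vartheta(a\alpha)=a\vartheta\alpha-a_t\iota\alpha,\qquad \eta=a^{-1}\vartheta(w\alpha)=(w/a)\vartheta\alpha-ca_t\iota\alpha .$$
Expanding the square and using (5), we get
$$\int am'|\iota\alpha|^2\le\int\Big(w|\bar\partial\alpha|^2+c|\xi|^2-(ca^2-w)|\vartheta\alpha|^2\Big). \tag{6}$$
Now $c\xi-\eta=a^{-1}(ca^2-w)\vartheta\alpha$, so $c^{-1}|c\xi-\eta|^2\le(ca^2-w)|\vartheta\alpha|^2$. Substituting this in (6) gives
$$\int am'|\iota\alpha|^2+\int c^{-1}|\eta|^2\le\int w|\bar\partial\alpha|^2+2\operatorname{Re}\int\langle\eta,\xi\rangle. \tag{7}$$

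*Step 3: the equation.* Give $H^0,H^1,H^2$ the equivalent norms with additional weights $c^{-1},a,w$ respectively. The two adjoints of $\bar\partial$ are then $c\,\vartheta(a\,\cdot)$ and $a^{-1}\vartheta(w\,\cdot)$.

Put $g=m'd\bar t\wedge h$, extended by zero, and let $\delta>0$. By (Q3), the Laplacian on $H^1$ plus $\delta$ is invertible. So there is $\alpha\in\mathcal D\cap H^1$ with
$$\bar\partial u+v+\delta\alpha=g,\qquad u=c\,\vartheta(a\alpha),\quad \beta=\bar\partial\alpha,\quad v=a^{-1}\vartheta(w\beta). \tag{8}$$
Here $u\in\operatorname{Dom}\bar\partial$ and $\beta\in\operatorname{Dom}\vartheta$. Since $\bar\partial\beta=0$, we have $\beta\in\mathcal D$.

Pairing (8) with $a\alpha$ gives
$$I:=\int\big(c^{-1}|u|^2+w|\beta|^2+\delta a|\alpha|^2\big)=\int am'\langle h,\iota\alpha\rangle .$$
By (6), $\int am'|\iota\alpha|^2\le I$. The Cauchy–Schwarz inequality therefore yields
$$I\le\int am'|h|^2. \tag{9}$$

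*Step 4: the error term.* We have $\bar\partial g=-m'd\bar t\wedge\bar\partial h\in H^2$. Hence (8) shows that $v\in\operatorname{Dom}\bar\partial$ and $\bar\partial v+\delta\beta=\bar\partial g$. Pairing this equation with $a\beta$ gives
$$\int\langle v,\vartheta(a\beta)\rangle+\delta\int a|\beta|^2=-\int am'\langle\bar\partial h,\iota\beta\rangle .$$
Apply (7) to the closed form $\beta$, for which $\eta=v$ and $\xi=\vartheta(a\beta)$. We obtain
$$\int am'|\iota\beta|^2+\int c^{-1}|v|^2\le2\Big|\int am'\langle\bar\partial h,\iota\beta\rangle\Big|\le\int am'|\bar\partial h|^2+\int am'|\iota\beta|^2 .$$
All terms are finite, so
$$\int c^{-1}|v|^2\le\int am'|\bar\partial h|^2. \tag{10}$$

Finally let $\delta\to0$. By (9), $\delta\alpha\to0$ in $H^1$. Weak limits of $u$ and $v$ solve the required equation. The estimates follow from (9) and (10), because $|t|^{2\kappa}\le c^{-1}$ and $am'\le\kappa^{-3}\epsilon^{-2}$. ∎

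## 5. The extension theorem

**Theorem 5.1.** *Let $(M,\omega)$ be tame. Assume that $dt\ne0$ along $Z=t^{-1}(0)$ and that $\omega|_Z$ is complete. Then for every $f\in A(Z)$ there is $F\in A(M)$ with $F=f\wedge dt$ on $Z$ and $\|F\|^2\le\pi\|f\|^2$.*

Theorem D is the case where $\omega$ is complete. We first construct approximate extensions. Fix $\kappa$, and let $\delta_0(t)$ be the Dirac mass in the variable $t$.

**Lemma 5.2.** *Let $\chi\in C_c^\infty(M,[0,1])$. For small $\epsilon$ there are smooth $L$-valued $(N,0)$-forms $h_\epsilon$ on $M_\epsilon$ such that, as $\epsilon\to0$,*
$$\limsup\frac1{\pi\epsilon^2}\int_{M_\epsilon}|h_\epsilon|^2\le\|f\|^2,\qquad
\limsup\frac1{\pi\epsilon^2}\int_{M_\epsilon}|\bar\partial h_\epsilon|^2\le\sup_Z|\bar\partial\chi|^2\,\|f\|^2,$$
*and $m_\epsilon'h_\epsilon\to\pi\delta_0(t)\,\chi f\wedge dt$ as distributions.*

*Proof.* Cover $Z\cap\operatorname{supp}\chi$ by finitely many coordinate polydiscs $U_j=P_j\times\{|t|<\epsilon_0\}$ on which $L$ is trivial. By (Q1), there are holomorphic forms $F_{j,\epsilon}$ on $U_j\cap M_\epsilon$, equal to $f\wedge dt$ on $Z\cap U_j$, with
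$$\frac1{\pi\epsilon^2}\int_{U_j\cap M_\epsilon}|F_{j,\epsilon}|^2\le\int_{U_j\cap Z}|f|^2. \tag{11}$$

Let $U\subset U_j$ be open and let $\zeta\ge0$ be continuous on $U$. For *any* holomorphic extensions $F_\epsilon$ of $f\wedge dt$ to $U\cap M_\epsilon$, we claim that
$$\liminf\frac1{\pi\epsilon^2}\int_{U\cap M_\epsilon}\zeta|F_\epsilon|^2\ge\int_{U\cap Z}\zeta|f|^2. \tag{12}$$
Indeed, fix $(z,0)\in U$. For small $\epsilon$ the disc $\{z\}\times\{|t|<\epsilon\}$ lies in $U$. By the mean value inequality, the average of $\zeta|F_\epsilon'|^2e^{-\varphi}$ over this disc is at least $(\inf\zeta)\,|f'(z)|^2e^{-\sup\varphi}$, with infimum and supremum taken over the disc. Upper semicontinuity of $\varphi$ and Fatou's lemma in $z$ give (12).

Now let $\zeta\ge0$ lie in $C_c(U_j)$. Apply (12) to $\zeta$ and to $\sup\zeta-\zeta$, and use (11). This gives
$$\frac1{\pi\epsilon^2}\int_{M_\epsilon}\zeta|F_{j,\epsilon}|^2\longrightarrow\int_Z\zeta|f|^2. \tag{13}$$
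If moreover $\zeta\in C_c(U_j\cap U_k)$, apply (12) to $(F_{j,\epsilon}+F_{k,\epsilon})/2$. The parallelogram law and (13) then give
$$\frac1{\pi\epsilon^2}\int_{M_\epsilon}\zeta|F_{j,\epsilon}-F_{k,\epsilon}|^2\longrightarrow0. \tag{14}$$

Choose nonnegative $\theta_j\in C_c^\infty(U_j)$ with $\sum\theta_j=1$ near $Z\cap\operatorname{supp}\chi$. Put $h_\epsilon=\chi\sum\theta_jF_{j,\epsilon}$. For small $\epsilon$,
$$\bar\partial h_\epsilon=\bar\partial\chi\wedge\sum_j\theta_jF_{j,\epsilon}+\chi\sum_{j,k}\theta_k\,\bar\partial\theta_j\wedge(F_{j,\epsilon}-F_{k,\epsilon}).$$
Both estimates now follow from (13), (14) and the convexity inequality $|\sum\theta_jF_{j,\epsilon}|^2\le\sum\theta_j|F_{j,\epsilon}|^2$.

For the last assertion, let $\zeta$ be a test function on $U_j$. The function $m'_\epsilon(|t|^2)$ is radial with integral $\pi$, so the mean value property gives
$$\int m_\epsilon'\,F'_{j,\epsilon}(z,t)\,\zeta(z,0)\,d\lambda=\pi\int f'(z)\zeta(z,0)\,d\lambda(z).$$
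Replacing $\zeta(z,0)$ by $\zeta(z,t)$ changes the left side by $O(\epsilon)$, by (11) and the local upper bound for $\varphi$. Apply this to $\chi\theta_j\zeta$ and sum over $j$. ∎

*Proof of Theorem 5.1.* Since $Z$ is complete, it carries compactly supported cutoffs that tend to $1$ and whose gradients tend uniformly to $0$. Extend them to $M$ with zero normal derivative along $Z$. This gives $\chi_j\in C_c^\infty(M,[0,1])$ with $\chi_j\to1$ on $Z$ and $\sup_Z|d\chi_j|\to0$.

Consider the $L^2$ spaces with the additional weight $|t|^{2\kappa}$. Since $\kappa<1$, the function $|t|^{-2\kappa}e^{\varphi}$ is locally integrable. Hence weak convergence in these spaces implies convergence as distributions on all of $M$.

Fix $j$. Apply Proposition 4.1 to the forms $h_\epsilon$ that Lemma 5.2 gives for $\chi_j$, and take weak limits as $\epsilon\to0$. We obtain $u_j$ and $v_j$ with
$$\bar\partial u_j+v_j=\pi\delta_0(t)\,\chi_j\,d\bar t\wedge f\wedge dt,$$
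$$\int|t|^{2\kappa}|u_j|^2\le\frac\pi{\kappa^3}\|f\|^2,\qquad\int|t|^{2\kappa}|v_j|^2\le\frac\pi{\kappa^3}\sup_Z|\bar\partial\chi_j|^2\,\|f\|^2 .$$

As $j\to\infty$ we have $v_j\to0$. So a weak limit $u$ of the $u_j$ satisfies $\bar\partial u=\pi\delta_0(t)\,d\bar t\wedge f\wedge dt$.

Thus $u$ is holomorphic off $Z$. Since $\partial_{\bar t}(1/t)=\pi\delta_0$, the function $u'-f'(z)/t$ is holomorphic in each chart $(z,t)$ along $Z$. Therefore $F_\kappa=tu$ is holomorphic on $M$ and equals $f\wedge dt$ on $Z$. Since $|t|^2\le|t|^{2\kappa}$, it satisfies $\|F_\kappa\|^2\le\pi\kappa^{-3}\|f\|^2$. Let $\kappa\to1$ and use Montel's theorem and Fatou's lemma. ∎

## 6. Families of leaf coverings

The first lemma is a version of a classical construction of Grauert and Demailly.

**Lemma 6.1.** *If $(X,\omega)$ is complete Kähler and $\Sigma$ is a nowhere dense analytic subset, then $X\setminus\Sigma$ is complete Kähler.*

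*Proof.* Take a locally finite family of open sets $V_j$ with the following data:

* holomorphic maps $g_j:V_j\to\mathbb C^{k_j}$ with zero set $\Sigma\cap V_j$ and $\ell_j:=-\log|g_j|^2>e$;
* real functions $\chi_j\in C_c^\infty(V_j)$ such that the sets $\{\chi_j>0\}$ cover $\Sigma$.

Put $\mu_j=\log\log\ell_j$ and $u_j=e^{-\mu_j}=1/\log\ell_j\in(0,1)$. Since $-\ell_j$ is psh, differentiation gives $i\partial\bar\partial u_j\ge i\partial\mu_j\wedge\bar\partial\mu_j$. Since $\partial u_j=-u_j\partial\mu_j$, the Cauchy–Schwarz inequality gives
$$i\partial\bar\partial(\chi_j^2u_j)\ge\tfrac12\chi_j^2\,i\partial\mu_j\wedge\bar\partial\mu_j-C_j\omega$$
for some constants $C_j>0$. Choose $\epsilon_j>0$ with $\sum\epsilon_jC_j\le1$. Then
$$2\omega+\sum\epsilon_j\,i\partial\bar\partial(\chi_j^2u_j)\ge\omega+\tfrac12\sum\epsilon_j\chi_j^2\,i\partial\mu_j\wedge\bar\partial\mu_j .$$
A path of finite length for the Kähler metric on the left converges in $X$. Its limit is not in $\Sigma$, because $\mu_j\to\infty$ there. ∎

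**Lemma 6.2.** *Let $\mathcal F$ be a regular foliation on $X$, and let $\omega$ be a complete Kähler metric on $X$. Let $t:M\to\Delta$ and $\rho:M\to X$ be a family of leaf coverings over the disc. Then $\omega_M=\rho^*\omega+i\,dt\wedge d\bar t$ is a tame Kähler metric, and it is complete on each fibre of $t$.*

*Proof.* The form $\omega_M$ is positive because $d\rho$ is injective on $\ker dt$. Clearly $|d\rho|\le1$.

A path of finite length in a leaf converges in $X$. It therefore eventually stays in one flow box, and hence in one plaque, where it converges. So the leaves are complete, and so are their coverings.

Let $W=P\times T$ be a flow box, where $P$ and $T$ are polydiscs centred at $0$ and the plaques are the sets $P\times\{\tau\}$. Let $z:\rho^{-1}(W)\to P$ be the first component of $\rho$. Then $(z,t):\rho^{-1}(W)\to P\times\Delta$ is a local biholomorphism. Thus $C=z^{-1}(0)$ is a Riemann surface on which $t$ is everywhere a local coordinate. In particular $C$ has no compact component.

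Plaques are simply connected. So each point of $\rho^{-1}(W)$ lies on a unique lift of a plaque to a fibre of $t$, and this lift meets $C$ exactly once. We obtain a bijection $P\times C\to\rho^{-1}(W)$. It sends $(b,g)$ to the time-one flow from $g$ of the vector field $\sum b_k\,\partial/\partial z_k$, defined by the coordinates $(z,t)$. The bijection is therefore holomorphic, and hence biholomorphic.

Finally, $P\times C$ is Stein and $H^2(P\times C,\mathbb Z)=0$. ∎

We prove Theorem C in a stronger form. Let $G^{(k)}$ be the $k$-fold fibre product of $G$ over $S$. For $g_1,\dots,g_k\in G_y$, put
$$B_k(g_1,\dots,g_k)=\sup\big\{|\det(f_i'(g_j))|^2:\ f_i\in A(G_y),\ \|f_i\|\le1\big\}.$$
The coefficients are taken in local frames of $K_{G/S}+L$. The function $B_1$ is the Bergman kernel.

**Theorem 6.3.** *Under the hypotheses of Theorem C, $\log B_k$ is psh on $G^{(k)}$ for every $k\ge1$.*

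*Proof.* By Lemma 6.1 we may replace $X$ by $X^\circ$.

*Upper semicontinuity.* Let $y_\nu\to y$, and let $f_\nu\in A(G_{y_\nu})$ have norm at most $1$. In charts where $s$ is a projection, the coefficients of the $f_\nu$ are locally uniformly bounded. This follows from the mean value inequality and the local upper bound for $\varphi$.

By Montel's theorem and a diagonal argument, a subsequence converges in these charts to a holomorphic form $f$ on $G_y$. Let $\zeta\in C_c(G,[0,1])$. A partition of unity, lower semicontinuity of $e^{-\varphi}$ and Fatou's lemma give $\int_{G_y}\zeta|f'|^2e^{-\varphi}d\lambda\le1$. Hence $\|f\|\le1$.

Applying this to almost extremal $k$-tuples shows that $B_k$ is finite and upper semicontinuous.

*The submean inequality.* Let $\gamma=(\gamma_1,\dots,\gamma_k)$ be a holomorphic map from a neighbourhood of $\overline\Delta$ into a small chart of $G^{(k)}$. Put $y(t)=s(\gamma_1(t))$ and
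$$M=\{(t,g)\in\Delta\times G:\ s(g)=y(t)\}.$$
This is a family of leaf coverings over $\Delta$. By Lemma 6.2, Theorem 5.1 applies to $M$ and the pullback of $L$.

We may assume $B_k(\gamma(0))>0$. Take $f_1,\dots,f_k$ in the unit ball of $A(G_{y(0)})$ with nonzero determinant at $\gamma(0)$. Extend them by Theorem 5.1 to forms $F_i=f_{i,t}\wedge dt$. By Fubini's theorem,
$$\frac1\pi\int_\Delta\|f_{i,t}\|^2\,d\lambda(t)\le1 .$$
The function $J(t)=\det\big(f'_{i,t}(\gamma_j(t))\big)$ is holomorphic, and $J(0)\ne0$. For almost every $t$,
$$\log|J(t)|^2\le\log B_k(\gamma(t))+\sum_i\log\|f_{i,t}\|^2 .$$
Each term on the right has integrable positive part. By Jensen's inequality, each $\log\|f_{i,t}\|^2$ has nonpositive mean over $\Delta$. Hence
$$\log|J(0)|^2\le\frac1\pi\int_\Delta\log|J|^2\,d\lambda\le\frac1\pi\int_\Delta\log B_k(\gamma(t))\,d\lambda(t).$$
Taking the supremum over the $f_i$ gives the submean inequality on all small discs. Together with upper semicontinuity, this proves that $\log B_k$ is psh. ∎

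## 7. Proof of Theorem A and consequences

*Proof of Theorem A.* Let $G$ be the holonomy groupoid of $\mathcal F|_{X^\circ}$ [Wi]. Its points are leafwise paths, two paths being identified when they have the same endpoints and the same holonomy germ. A holonomy map $T\to T'$ between the transversals of flow boxes $P\times T$ and $P'\times T'$ gives a holomorphic chart $P\times P'\times T$. Countably many such charts cover $G$.

The space $G$ is Hausdorff. Points with different endpoints are clearly separated. If two holonomy maps have different germs at one point of a connected transversal, then they have different germs at all its points, by the identity theorem. So the corresponding charts are disjoint.

Let $s,\rho:G\to X^\circ$ be the two endpoint maps. They form a family of leaf coverings with fibres $G_x=\widehat\Lambda_x$, and $K_{G/X^\circ}=\rho^*K_{\mathcal F}$. We apply Theorem 6.3 to $\rho^*L$.

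(1) The constant paths form a holomorphic section of $s$, and $B_{\mathcal F}$ is the restriction of $B_1$ to this section. So $\log B_{\mathcal F}$ is psh.

(2) If $d(x)\ne0$, then $B_{\mathcal F}$ is positive somewhere on the leaf through $x$. Since $X^\circ$ is connected, $\log B_{\mathcal F}$ is locally integrable. It extends as a psh weight across $X\setminus X^\circ$, which has codimension at least two.

(3) Let $k\le\sup d$ be a positive integer. The function $B_k$ vanishes identically on $(G_x)^k$ exactly when $d(x)<k$. So $B_k\not\equiv0$.

The map $G^{(k)}\to X^\circ$ is a surjective submersion with connected fibres. Hence $G^{(k)}$ is connected and $\log B_k$ is locally integrable. Near any point of $X^\circ$ there is therefore a holomorphic section $\sigma$ of this map with $\log B_k\circ\sigma\not\equiv-\infty$. This psh function equals $-\infty$ on $\{d<k\}$.

Thus each set $\{d<k\}$ is locally pluripolar. So is their countable union $\{d<\sup d\}$. ∎

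*Proof of Corollary B.* Let $\mathcal F=\ker dp$. In a flow box $P\times T$, the map $p$ factors through a map $p_0:T\to Y$, and $\dim T=\dim Y$. Hence $X'$ is a union of leaves. These leaves are the components of the fibres $X'_y$, and they have trivial holonomy.

The natural map $K_{\mathcal F}\to K_{X/Y}$ is $f\mapsto(f\wedge p^*dy)/dy$. In a flow box it is multiplication by $\det dp_0$. It extends to $X$ by Hartogs' theorem, and it is an isomorphism on $X'$.

If $\sigma_R$ is its local expression, then the relative Bergman weight on $X'$ equals $\log B_{\mathcal F}+\log|\sigma_R|^2$. Theorem A and the Poincaré–Lelong formula finish the proof. ∎

Theorem A also gives a global stability statement.

**Corollary 7.1.** *In Theorem A, let $(X,\omega)$ be compact Kähler and assume $c_1(K_{\mathcal F}+L)=0$. If $d(x)\ne0$ for one $x$, then all leaves have finite holonomy and uniformly bounded volume.*

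*Proof.* The curvature of $\log B_{\mathcal F}$ is a positive current in the zero class, so it vanishes. Thus $\log B_{\mathcal F}$ is a pluriharmonic weight on all of $X$.

Let $(f_i)$ be an orthonormal basis of any $A(\widehat\Lambda_x)$. Locally $\sum|f_i'|^2=|h|^2$, with $h$ holomorphic and nowhere zero. Applying the Laplacian to $\sum|f_i'/h|^2=1$ shows that every $f_i'/h$ is constant. So $d(x)=1$, and the measure $B_{\mathcal F}e^{-\varphi}$ has mass $1$ on $\widehat\Lambda_x$.

The map $\det\mathcal F\to\bigwedge^{\operatorname{rk}\mathcal F}T_X$ is holomorphic on $X$, and $\varphi$ is locally bounded above. By compactness, the leafwise volume form of $\omega$ is at most $C\,B_{\mathcal F}e^{-\varphi}$ for a single constant $C$. Hence every holonomy covering has volume at most $C$, which gives both claims. ∎

**Relation with Brunella's theorem.** Theorem C applies to the universal coverings of the leaves whenever they form a Hausdorff family. In rank one it applies to Brunella's covering tubes [Br], after removing the points not mapped into $X^\circ$. These points are discrete in each fibre, so removing them does not change the Bergman kernel. The Bergman kernel of a simply connected curve is a fixed multiple of its Poincaré metric, or zero in the nonhyperbolic case. So for trivial $L$ we recover Brunella's variation theorem, given his construction of the tubes.

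## 8. Limits of the theorem

In these examples $L$ is trivial.

1. **Completeness cannot be dropped.** The discs of the Hartogs domain $\{|z|<e^{-u(t)}\}$ satisfy $\log B(t,0)=2u(t)-\log\pi$. This need not be subharmonic.

2. **The Kähler condition cannot be dropped.** The Blanchard–Atiyah family of two-dimensional tori $p:X=\mathcal O(1)^{\oplus2}/\mathbb Z^4\to\mathbb P^1$ has a nonzero holomorphic 2-form on each fibre. But $K_{X/\mathbb P^1}=p^*\mathcal O(-2)$ is not pseudoeffective.

3. **Holonomy coverings cannot be replaced by the leaves.** Take the quotient of $\mathbb C\times\mathbb P^1$ by $(z,\zeta)\sim(z+1,\zeta)\sim(z+i,e^{2\pi i\theta}\zeta)$, with $\theta$ irrational, and its horizontal foliation. Two leaves are elliptic curves and all others are copies of $\mathbb C^*$. The Bergman kernel of the leaves is nonzero exactly on the two curves, so its logarithm is not psh.

4. **Universal coverings and pluricanonical kernels fail in general.** Let $X$ be $\mathbb P^1\times\Delta$ minus the points $0,1,\infty$ of the central fibre. It is complete Kähler by Lemma 6.1. Only the central fibre is hyperbolic. It is also the only fibre with a nonzero $L^{2/3}$ tricanonical form, for example $dz^{3}/(z^2(z-1)^2)$. In both cases the resulting kernel is nonzero only on the central fibre, so its logarithm is not psh.
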